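# Random Eulerian tours: the spectral gap of Kotzig's chain and an almost-linear-time directed sampler

Claude

*Autonomous unpublished manuscript*

## Abstract

Kotzig's Markov chain on the Eulerian tours of an undirected graph picks two visits to a vertex and reverses the subtrail between them. We prove that its relaxation time lies between $m/2$ and $m$ on every graph with $m$ edges and more than one tour. We deduce an $O(m^{3/2}\log m)$ mixing time, an $\tilde O(m\sqrt n)$-time sampler for $n$-vertex graphs, and an $\tilde O(m^3/\varepsilon^2)$-time approximate counting algorithm. For directed graphs we sample an Eulerian tour in $m^{1+o(1)}$ time, improving Anari's $\tilde O(m^{3/2})$ bound to the optimal exponent.

## 1. Introduction

Bals, Pissis and Tinca [1] list $z$ Eulerian trails of a digraph in optimal time $O(m+z)$. Kurita and Wasa [2] give optimal enumeration for undirected graphs. The number of trails is typically exponential, so a feasible listing reaches only a tiny part of them. We study how quickly one can produce a *uniformly random* trail.

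### Previous results

**Directed graphs.** The BEST theorem reduces sampling a tour to sampling an arborescence. This takes time on the scale of $mn$ by random walks [3], or matrix-multiplication time by determinants [4]. The best bound in terms of $m$ is Anari's $\tilde O(m^{3/2})$ [5].

**Undirected graphs.** Exact counting is #P-complete [6]. Tetali and Vempala [7] proposed sampling with Kotzig's reversals [8]. Their rapid-mixing statement covers maximum degree at most 6, and I know of no earlier polynomial bound for general graphs.

Polynomial-time sampling and approximate counting were obtained only recently, by Chen and Liu [9]. They combine a reduction of Ge and Štefankovič [10] with an algorithm for common bases of two matroids (see also [11]). Their stated, unoptimized time for common bases on $N$ elements is $\tilde O(N^{13}/\varepsilon^2)$. Their algorithm uses a different Markov chain.

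### New results

Graphs are connected and Eulerian, with $n$ vertices and $m$ edges. Loops and parallel edges are allowed. A tour has no starting point, and an undirected tour has no direction. Running times are for a word RAM that can draw uniform random integers.

One step of **Kotzig's chain** is as follows.

1. Choose uniformly one of the $m$ visits that the tour makes to vertices.
2. Choose uniformly another visit to the same vertex. If there is none, stay put.
3. With probability $1/2$, reverse the subtrail between the two visits.

**Theorem 1.** On every undirected Eulerian graph with more than one tour, the spectral gap of Kotzig's chain lies in $[1/m,\,2/m]$. The value $1/m$ is attained by arbitrarily large 4-regular graphs.

**Theorem 2.** For every undirected Eulerian graph and $0<\varepsilon<1/2$:

- (a) From any start, Kotzig's chain is within total variation distance $\varepsilon$ of uniform after $O(m^{3/2}\log m+m\log(1/\varepsilon))$ steps.
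- (b) A tour within distance $\varepsilon$ of uniform can be sampled in time $O(m\sqrt n\log^2m+m\log m\log(1/\varepsilon))$.
- (c) The number of tours can be estimated within a factor $1\pm\varepsilon$, with probability at least $3/4$, in time $O(m^3\varepsilon^{-2}\log m)$.

**Theorem 3.** In every Eulerian digraph, a tour within distance $\varepsilon$ of uniform can be sampled in time
$$m\cdot 2^{O(\sqrt{\log m\,\log\log m})}\cdot\operatorname{polylog}(1/\varepsilon).$$
The same holds for a uniform arborescence with a given root.

Trails with distinct endpoints reduce to tours by adding one edge. In a directed multigraph, every vertex sequence of an Eulerian trail comes from the same number of edge sequences. So Theorem 3 also samples the *node-distinct* trails of [1], such as the strings with a given $k$-mer multiset.

### Methods and credit

Theorem 1 uses the Bochner method [12], which was applied to counting problems in [13, 9]. The new ingredient is a signed sum of squares indexed by the partitions of the graph into two circuits.

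Theorem 2 adds the comparison of adjacent levels used for high-dimensional expanders [14, 15]. Miao and Yin [16] use a related passage from $L^2$ estimates and marginal bounds to fast mixing. The proofs of Theorems 1 and 2 are self-contained.

Theorem 3 uses Anari's Markov chain and degree reduction as black boxes. The new ingredient is a data structure that performs a step in $m^{o(1)}$ amortized time instead of $\tilde O(\sqrt m)$. It draws on the sample-or-split idea of Henzinger and King [17] and on expander hierarchies [18].

## 2. Transitions and moves

In Sections 2–4, $G$ is undirected and vertex $v$ has degree $2d_v$, so $\sum_v d_v=m$. Each edge has two distinguishable half-edges.

A *transition* is an unordered pair of half-edges at one vertex. A *transition system* partitions all half-edges into transitions, and so decomposes the edges into circuits (closed trails). A *tour* is a system with one circuit. Let $\Omega$ be the set of tours and $\mu$ the uniform measure on it.

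**Moves.** A *quad* of a system is the union of two of its transitions at one vertex. Deleting the two transitions of a quad $Q$ from a tour $C$ leaves two trails with ends in $Q$. Of the three pairings of $Q$, one closes each trail separately and gives two circuits. The other two give tours: $C$, and the tour $C^Q$ obtained by reversing one trail.

For a quad $Q$ at $v$, put $w_Q=w_v=1/(d_v-1)$. Define
$$\nabla_Qf(C)=f(C)-f(C^Q),\qquad \Delta f(C)=\sum_{Q\text{ quad of }C}w_Q\nabla_Qf(C).$$
Kotzig's chain has transition matrix $P=I-\Delta/m$. It is symmetric and lazy, so $0\preceq P\preceq I$. Write
$$\mathcal E(f)=\mathbb E_\mu[f\,\Delta f]=\tfrac12\,\mathbb E_\mu\sum_Qw_Q(\nabla_Qf)^2 .$$

**Excursions.** Deleting all $d=d_v$ transitions at $v$ from a tour leaves $d$ trails $E_1,\dots,E_d$, called *excursions*. Fix a direction for $E_1$. The ways to complete the excursions to a tour correspond bijectively to the ways to order and orient $E_2,\dots,E_d$. There are $2^{d-1}(d-1)!=(2d-2)!!$ of them.

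For a half-edge $h$ at $v$, let $h^*$ be the other end of its excursion. Suppose $d\ge2$. Given the excursions, the partner of $h$ is uniform among the $2d-2$ half-edges other than $h$ and $h^*$. Hence, for $h'\neq h$ at $v$,
$$\mu(\{h,h'\}\in C)=\frac{\mu(h^*\ne h')}{2d-2}.\tag{1}$$

**Pinning.** Let $S$ be a set of transitions contained in some tour. Form $G/S$ by moving each transition of $S$ to a new vertex of degree 2 and discarding isolated vertices. This graph is connected and Eulerian. Its tours are exactly the tours of $G$ that contain $S$, and its moves are moves of $G$.

**Lemma 4 (Kotzig).** The chain is irreducible.

*Proof.* Induct on $\sum_v(d_v-1)$. If this is zero, there is one tour. Otherwise take a half-edge $h$ at a vertex with $d\ge2$.

Write a tour as $E_1E_2\cdots E_d$, with $E_1$ ending in $h$. We can pair $h$ with either end of any $E_j$, $j\ge2$: reverse $E_j$ if necessary, then reverse $E_2\cdots E_j$. This reaches all but one of the $2d-1\ge3$ possible partners of $h$.

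Any two tours can therefore be moved to tours with the same transition at $h$. Pin that transition and apply induction. ∎

## 3. The spectral gap

Fix $f:\Omega\to\mathbb R$. Let $Y$ be a transition system with exactly two circuits, and orient both circuits arbitrarily. A quad of $Y$ is *joining* if it contains one transition from each circuit.

Both other pairings of a joining quad $Q$ give tours. One of them, $Y_Q^+$, respects both orientations. The other, $Y_Q^-$, reverses one circuit. Put
$$g_Q(Y)=f(Y_Q^+)-f(Y_Q^-),\qquad J=\sum_Y\Big(\sum_{Q\text{ joining}}w_Q\,g_Q(Y)\Big)^2 .$$
Reversing one circuit changes the sign of every $g_Q(Y)$. So the products $g_Q(Y)g_R(Y)$ do not depend on the orientations.

**Lemma 5.** $\displaystyle\sum_C(\Delta f(C))^2\ \ge\ J+\sum_Cf(C)\,\Delta f(C).$

*Proof.* Let $D_v$ be the sum of $(f(C)-f(C^Q))^2$ over unordered moves $\{C,C^Q\}$ at $v$. Then $\sum_Cf\Delta f=\sum_vw_vD_v$, where sums are over vertices with $d_v\ge2$. Expand
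$$\sum_C(\Delta f)^2-J=\sum_C\sum_{Q,R}w_Qw_R\,\nabla_Qf\,\nabla_Rf-\sum_Y\sum_{Q,R}w_Qw_R\,g_Q\,g_R.\tag{2}$$
Two quads of one system are equal, are disjoint, or share exactly one transition. We treat these cases in turn.

**Equal quads.** Each unordered move occurs twice in the first sum of (2). It occurs once in the second, with $Y$ given by the third pairing of its quad. These terms contribute $\sum_vw_v^2D_v$.

**Disjoint quads.** Group the terms by $Q$, $R$ and the transitions outside $Q\cup R$. The two quads may be at the same vertex. All terms in a group have the same weight $w_Qw_R$.

In a nonempty group the outside transitions close no circuit, so they form four trails with ends in $Q\cup R$. The number of trails running from $Q$ to $R$ is even and positive.

*Two trails from $Q$ to $R$.* No $Y$ contributes, because two circuits that each pass through both quads give four such trails.

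One trail has both ends in $Q$ and one has both ends in $R$. A choice of pairings gives a tour exactly when it closes neither of these trails. The tours therefore form a $2\times2$ grid, with values $f_{00},f_{01},f_{10},f_{11}$, and
$$\sum_C\nabla_Qf\,\nabla_Rf=(f_{00}-f_{01}-f_{10}+f_{11})^2\ge0 .$$

*Four trails from $Q$ to $R$.* Index the three pairings of the four trails by $\mathbb Z_3$. Let $(i,j)$ be the system that uses pairing $i$ at $Q$ and pairing $j$ at $R$. It is a tour if $i\ne j$. If $i=j$, it has two circuits and both quads are joining. Set
$$a_j=f(j-1,j)-f(j+1,j),\qquad b_i=f(i,i-1)-f(i,i+1).$$

At the tour $(i,j)$, the pair $(\nabla_Qf,\nabla_Rf)$ equals $(a_j,-b_i)$ if $i=j-1$, and $(-a_j,b_i)$ if $i=j+1$. In both cases the product is $-a_jb_i$.

At $Y=(j,j)$, each oriented circuit has one trail directed from $Q$ to $R$ and one directed back. The orientation-respecting join pairs each forward trail with the backward trail of the other circuit. This is the same pairing of trails at $Q$ as at $R$. Hence $g_Qg_R=a_jb_j$.

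Since $\sum_ib_i=-\sum_ja_j$, the group contributes $w_Qw_R$ times
$$-\sum_{i\ne j}a_jb_i-\sum_ja_jb_j=\Big(\sum_ja_j\Big)^2\ge0 .$$

**Quads sharing one transition.** Now $Q\cup R$ is a set of six half-edges at one vertex $v$. Group the terms by this set and the transitions outside it. All terms in a group have weight $w_v^2$.

The outside transitions form three trails $E_1,E_2,E_3$. Give each a reference direction. The eight tours in the group are
$$E_1^{x_1}E_2^{x_2}E_3^{x_3},\qquad x\in\{\pm1\}^3,$$
and the three moves each change one sign. Let $a_i(x)$ be $f(x)$ minus the value of $f$ after changing $x_i$. The first sum of (2) contributes $\sum_x\sum_{i\ne j}a_i(x)a_j(x)$.

A system $Y$ in this group has one circuit consisting of a single trail. Say its circuits are $E_1^{x_1}$ and $E_2^{x_2}E_3^{x_3}$. Its two orientation-respecting joins are
$$E_1^{x_1}E_2^{x_2}E_3^{x_3}\quad\text{and}\quad E_1^{x_1}E_3^{x_3}E_2^{x_2}.$$
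The first is the tour $x$. The second, read backwards, is the tour $-x$. Thus $g_Qg_R=a_1(x)a_1(-x)$.

Each such $Y$ arises from four vectors $x$ and has two ordered pairs $(Q,R)$. So the second sum of (2) contributes $\frac12\sum_i\sum_xa_i(x)a_i(-x)$.

These quadratic forms are diagonal in the Fourier basis of the cube. So is $\frac12\sum_i\sum_xa_i(x)^2$, the sum of squared differences over the cube's twelve moves. On a character of degree $s$, the three forms have eigenvalues $4s(s-1)$, $2s(-1)^s$ and $2s$, respectively. For $s=0,1,2,3$,
$$4s(s-1)-2s(-1)^s\ge2s .$$
So the group contributes at least $w_v^2$ times the sum of squared differences over its moves.

Each move at $v$ lies in exactly $d_v-2$ such cubes, one for each further transition at $v$. This case therefore contributes at least $\sum_vw_v^2(d_v-2)D_v$.

Adding the three cases, (2) is at least $\sum_vw_v^2(d_v-1)D_v=\sum_vw_vD_v$. ∎

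**Proof of Theorem 1.** Since $J\ge0$, Lemma 5 gives $\lambda^2\ge\lambda$ for each eigenvalue $\lambda\ge0$ of $\Delta$. By Lemma 4, only constants have eigenvalue zero. Hence
$$\operatorname{Var}_\mu f\le\mathcal E(f),\tag{3}$$
and the gap of $P$ is at least $1/m$.

For the upper bound, take a transition that occurs in some tour at a vertex with $d_v\ge2$, and let $f$ be its indicator. Its mean $p$ is at most $1/2$ by (1). The moves that destroy the transition have total weight 1. So $\mathcal E(f)=p\le2\operatorname{Var}f$.

For sharpness, double every edge of a cycle of length at least 3. Say that a tour has a *U-turn* at $v$ if it pairs parallel edges there. A tour has at most one U-turn.

- If it has none, the move at $v$ creates one at $v$.
- If it has one at $v$, the move at $v$ removes it and all other moves keep it.

For $u\ne v$, the function $f=\mathbf 1[\text{U-turn at }u]-\mathbf 1[\text{U-turn at }v]$ therefore satisfies $\Delta f=f$. ∎

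## 4. Mixing, sampling and counting

The gap alone gives mixing time $O(m^2\log m)$. We improve this using the fact that (3) holds in every pinned graph $G/S$. Assume $m\ge2$.

**Lemma 6.** If a transition $t$ occurs in some tour, then $\mu(t\in C)\ge1/(2m^3)$.

*Proof.* Let $t=\{h,h'\}$ be at $v$. We may assume $d_v\ge2$. Consider a tour with $h^*=h'$. The excursion with these ends shares a vertex $u\ne v$ with another excursion, since otherwise $G/\{t\}$ would be disconnected. A move at $u$ using one transition from each of the two excursions gives a tour with $h^*\ne h'$.

Every tour has at most $\binom m2$ neighbours, so $\mu(h^*\ne h')\ge1/m^2$. Now apply (1). ∎

*Mark* one half-edge at each vertex. Let $B(C)$ be the set of transitions of $C$ that contain no marked half-edge. It has size $r=m-n$ and determines $C$.

**Lemma 7.** Let $S$ be a subset of some $B(C)$, and let $\varphi$ be a real function on transitions. Conditionally on $S\subseteq B$,
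$$\operatorname{Var}\sum_{t\in B\setminus S}\varphi(t)\le2\,\mathbb E\sum_{t\in B\setminus S}\varphi(t)^2 .$$

*Proof.* Passing to $G/S$, assume $S=\emptyset$. Set $\varphi=0$ on transitions that contain a mark. By (3), it suffices to bound the contribution of each vertex $v$ to the Dirichlet form.

Condition on all transitions outside $v$, and put $d=d_v$. Let $\Phi=\sum\varphi(t)$ and $q=\mathbb E\sum\varphi(t)^2$, with sums over the tour's transitions at $v$. We show that $\mathcal E(\Phi)\le2q$ in this pinned graph.

*Case $d=2$.* There are two tours, each with one unmarked transition at $v$. If their values are $a$ and $b$, then $\mathcal E(\Phi)=(a-b)^2/2\le a^2+b^2=2q$.

*Case $d=3$.* On the cube of Lemma 5,
$$\Phi=\varphi_{12}(x_1,x_2)+\varphi_{23}(x_2,x_3)+\varphi_{31}(x_3,x_1),\qquad\mathcal E(\Phi)=\sum_{A\subseteq\{1,2,3\}}|A|\,\hat\Phi(A)^2 .$$
A Fourier coefficient of degree 1 comes from two summands, one of degree 2 comes from one summand, and the coefficient of degree 3 vanishes. Cauchy–Schwarz and Parseval give $\mathcal E(\Phi)\le2q$.

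*Case $d\ge4$.* Subtract a constant from $\varphi$ on all transitions at $v$ so that $\mathbb E\Phi=0$. This keeps $\mathcal E(\Phi)$ and does not increase $q$.

Let $s_Q$ and $s'_Q$ be the sums of $\varphi$ over the two transitions on $Q$ before and after the move. By symmetry of the moves,
$$(d-1)\,\mathcal E(\Phi)=\mathbb E\sum_Qs_Q^2-\mathbb E\sum_Qs_Qs'_Q .$$
The first term equals $(d-2)q+\operatorname{Var}\Phi$.

Each old transition on $Q$ meets each new one in exactly one half-edge. Thus $s_Qs'_Q$ is the sum, over $h\in Q$, of the product of the old and new values of $\varphi$ at $h$.

Fix $h$ and write the tour as $E_1\cdots E_d$, with $E_1$ ending in $h$. The old partner of $h$ is the first end of $E_2$. Its $d-1$ possible new partners are the last ends of $E_2,\dots,E_d$. Write $y_i\pm z_i$ for the values of $\varphi(\{h,\cdot\})$ on the two ends of each of the $d-1$ excursions other than $E_1$. Their order and directions are uniform, so the expected contribution of $h$ is
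$$\frac1{d-1}\sum_i\Big(y_i^2-z_i^2+\sum_{j\ne i}y_iy_j\Big)\ \ge\ -\frac1{d-1}\sum_iz_i^2\ \ge\ -\mathbb E\,\varphi(\text{transition at }h)^2 .$$

Summing over $h$ gives $\mathbb E\sum_Qs_Qs'_Q\ge-2q$. By (3) in the pinned graph,
$$(d-1)\,\mathcal E(\Phi)\le dq+\operatorname{Var}\Phi\le dq+\mathcal E(\Phi).$$
So $\mathcal E(\Phi)\le dq/(d-2)\le2q$. ∎

**Lemma 8.** There is an absolute constant $c$ such that every $f\ge0$ with $\mathbb E_\mu f=1$ satisfies
$$\log\mathbb E_\mu f^2\le c\,(1+y)^2\log m,\qquad\text{where } y=\mathcal E(f)/\mathbb E_\mu f^2 .$$

*Proof.* Fix any marks for now. Draw $C\sim\mu$, order $B(C)$ uniformly at random, and let $S_j$ be the set of the first $j$ elements. Given $S_j$, the tour is uniform in $G/S_j$. Put
$$f_j(S)=\mathbb E[f(C)\mid S_j=S],\qquad a_j=\mathbb Ef_j(S_j)^2,\qquad\rho_j=1-a_{j-1}/a_j .$$
Then $1=a_0\le\dots\le a_r=\mathbb Ef^2$.

*Step 1: a crude bound.* By Lemma 6 in $G/S_{j-1}$, every possible $j$-th element has conditional probability at least $1/(2m^4)$. Since $f\ge0$, this gives $f_j(S_j)\le2m^4f_{j-1}(S_{j-1})$. Hence
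$$a_j\le2m^4a_{j-1}.\tag{4}$$

*Step 2: $\lambda_j=j\rho_j/(r-j)$ is nondecreasing for $1\le j<r$.* Condition on $S_{j-1}=S$, and let $t,t'$ be the next two elements. The function $\varphi(t)=f_j(S+t)-f_{j-1}(S)$ has conditional mean zero. Since $|B\setminus S|=r-j+1$, Lemma 7 gives
$$\mathbb E[\varphi(t)\varphi(t')\mid S]\le\frac{\mathbb E[\varphi(t)^2\mid S]}{r-j}.$$

Let $g$ be the average of $f_j$ over the $j+1$ subsets of $S_{j+1}$ of size $j$. Expanding its square,
$$\mathbb Eg^2\le\frac{a_j}{j+1}+\frac j{j+1}\Big(a_{j-1}+\frac{a_j-a_{j-1}}{r-j}\Big)=a_j(1-\kappa_j\rho_j),\qquad\kappa_j=\frac{j(r-j-1)}{(j+1)(r-j)}.$$
Also $a_j=\mathbb E[g\,f_{j+1}(S_{j+1})]$, so $a_j^2\le a_{j+1}\mathbb Eg^2$. Together these give $\rho_{j+1}\ge\kappa_j\rho_j$, which is the claim.

*Step 3: choosing the marks.* Let $\ell=\lfloor r/(4(1+y))\rfloor$. If $\ell<2$, then $r<8(1+y)$ and (4) proves the lemma. So assume $\ell\ge2$.

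Choose the marks independently and uniformly, and pin $S_{r-\ell}$. Let $b_v$ be the number of unpinned transitions at $v$. Given $C$, we have $\mathbb E[b_v-1]=(d_v-1)\ell/r$.

In the pinned graph the quads at $v$ have total weight $b_v/2$ if $b_v\ge2$, and $0$ otherwise. This is at most $b_v-1$. Given $C$, the transitions at $v$ play symmetric roles. So each quad at $v$ has expected weight at most
$$\frac{(d_v-1)\ell/r}{\binom{d_v}2}\le\frac{2\ell}r\,w_v .$$

Apply (3) in the pinned graph and average. For some choice of marks,
$$a_r-a_{r-\ell}=\mathbb E\operatorname{Var}(f\mid S_{r-\ell})\le\frac{2\ell}r\,\mathcal E(f)\le\frac{a_r}2 .$$
Fix these marks.

*Step 4: summing over levels.* By Steps 2 and 3,
$$1\ge\log\frac{a_r}{a_{r-\ell}}\ge\sum_{j=r-\ell+1}^{r-1}\rho_j\ge\lambda_{r-\ell}\,\frac{\ell(\ell-1)}{2r}.$$
So $\lambda_{r-\ell}\le4r/\ell^2$. By Step 2 again, $\rho_j\le k/j$ for all $j\le r-\ell$, where $k=4r^2/\ell^2\le256(1+y)^2$.

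Use (4) for $j\le2k$. For $2k<j\le r-\ell$, use $\log(a_j/a_{j-1})\le2\rho_j\le2k/j$. The last $\ell$ levels contribute at most $\log2$. Altogether $\log a_r=O(k\log m)$. ∎

**Proof of Theorem 2(a).** Let $f_s$ be the density of the chain with respect to $\mu$ after $s$ steps, and put $K_s=\log\mathbb Ef_s^2$. Since $P^2\preceq P$,
$$K_{s+1}\le K_s-\frac{\mathcal E(f_s)}{m\,\mathbb Ef_s^2}.$$

While $K_s\ge4c\log m$, Lemma 8 gives $\mathcal E(f_s)/\mathbb Ef_s^2\ge\frac12\sqrt{K_s/(c\log m)}$. So $\sqrt{K_s}$ falls by at least $1/(4m\sqrt{c\log m})$ per step. Once $K_s<4c\log m$, Theorem 1 gives distance $\varepsilon$ after $O(m\log(m/\varepsilon))$ further steps. The total number of steps is
$$O\big(m\sqrt{K_0\log m}+m\log(m/\varepsilon)\big).\tag{5}$$
Finally, $|\Omega|\le\prod_v(2d_v-1)!!$, so $K_0\le\log|\Omega|\le m\log(2m)$. ∎

**Proof of Theorem 2(b).** Find a tour in linear time. Store its half-edge sequence in a balanced tree that supports rank, split, concatenation and reversal. A step of the chain then takes $O(\log m)$ time.

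Before running the chain, visit each vertex once and reassemble its excursions uniformly at random. This takes $O(m\log m)$ time in total. Any given tour results with probability at most $\prod_v1/(2d_v-2)!!$. The density is therefore at most
$$\prod_v\frac{(2d_v-1)!!}{(2d_v-2)!!}\le(2m)^n .$$
Apply (5) with $K_0\le n\log(2m)$. ∎

**Proof of Theorem 2(c).** We first assume exact uniform samples. Take a half-edge $h$ at a vertex with $d\ge2$. Draw $O(\log m)$ tours, and let $h'$ be the least frequent value of $h^*$ among its $2d-1\ge3$ candidates. By Hoeffding's inequality, $p=\mu(h^*\ne h')\ge1/2$ except with probability $1/(100m)$.

Pin $\{h,h'\}$ and repeat. After $r\le m$ stages one tour remains. If stage $i$ has parameters $d_i$ and $p_i$, then (1) gives
$$|\Omega|=\prod_{i=1}^r\frac{2d_i-2}{p_i}.$$

Estimate each $p_i$ independently by averaging $N$ observations, spaced $m$ steps apart, along a stationary run of the chain. By Theorem 1, observations $j$ apart have correlation at most $e^{-j}$. So each estimate is unbiased with relative variance $O(1/N)$.

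Take $N$ to be a large constant times $m/\varepsilon^2$. The product of the estimates then has relative variance $O(m/N)$, and Chebyshev's inequality gives the required accuracy. The cost is $O(m\cdot Nm\log m)$.

Replacing the $O(m\log m)$ exact samples by samples from (b), with inverse-polynomial error, adds at most $1/100$ to the failure probability. ∎

## 5. Directed tours

Consider a list of $N$ points with a matching on them. An edge *crosses* an interval $I$ of the list if exactly one of its ends lies in $I$.

**Theorem 9.** There is a data structure supporting two operations:

- cut the list at up to four gaps and concatenate the pieces in any order;
- given an interval, return a random crossing edge, or report that there is none.

Each returned edge is exactly uniform, conditionally on the entire past. With probability $1-\delta$, any $T$ adaptively chosen operations take total time
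$$(N+T)\,2^{O(\sqrt{\log N\log\log N})}\log(2T/\delta).$$

### 5.1 Theorem 9 implies Theorem 3

In a 2-in/2-out digraph, *flipping* a vertex exchanges the successors of its two incoming arcs. The *flip–repair walk* flips a uniform vertex $u$, which splits the tour into two circuits. It then flips a uniform vertex among those lying on both circuits, a set that includes $u$.

We use two results of Anari [5, Theorems 3 and 4, and Section 3].

- **Mixing.** On a 2-in/2-out digraph with $N$ arcs, the flip–repair walk is within distance $\varepsilon$ of uniform after $O(N\log N\log(N/\varepsilon))$ steps from any tour.
- **Switching networks.** For $d\ge2$, a randomized construction gives a $d$-wire network of $d\operatorname{polylog}(d/(\eta\delta))$ binary switches. With probability $1-\delta$, a uniform setting of its switches realizes each permutation of the wires with probability within a factor $e^{\pm\eta}$ of $1/d!$.

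As in [5], suppress the vertices of out-degree 1 and replace the others by such networks, with $\eta,\delta=\Theta(\varepsilon/m)$. The result is a 2-in/2-out digraph with $N=m\operatorname{polylog}(m/\varepsilon)$ arcs. Except with probability $O(\varepsilon)$, all original tours have the same number of lifts up to a factor $e^{O(\varepsilon)}$. So it suffices to run the walk on this digraph.

List its arcs in tour order, and match the two incoming arcs of each vertex. Suppose $u$ has incoming arcs $a$ and $a'$, with $a$ first. Flipping $u$ splits off the interval $I=(a,a']$ as a circuit. The possible repairs are exactly the matching edges that cross $I$.

If the repair is at $v\ne u$, cut the list after the four incoming arcs of $u$ and $v$. Exchanging the second and fourth pieces gives the new tour. Thus a step costs two operations of Theorem 9. We stop and output an arbitrary tour if the time bound is exceeded.

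For arborescences, start the tour with a fixed arc out of the root, and take the last exit from every other vertex. By the BEST bijection, each arborescence directed towards the root arises from equally many tours. Reversing all arcs handles the other direction. ∎

### 5.2 The structure

We group the points into blocks and connect the blocks by a much smaller *skeleton* graph, stored recursively. A crossing skeleton edge is used to propose a crossing edge. If proposals usually fail, the query has exposed a sparse cut, and we split the structure along it.

Assume $N$ is larger than a suitable constant. Put
$$L=\lceil\log_2N\rceil,\qquad k=2^{\lceil\sqrt{L\log_2L}\rceil},\qquad\alpha=\frac1{80L^2},\qquad\beta=\frac{16L}\alpha .$$
The notation $O^*(\cdot)$ hides factors $2^{O(\sqrt{L\log L})}$. The list is kept in a balanced tree, so points can be compared in $O(L)$ time.

**The recursion tree.** We use a fixed binary tree of *nodes*, each with a capacity. The root has capacity $N$. A node $D$ of capacity $M<32k$ is a leaf. Otherwise it has two children:

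- an *overflow child* $D_o$ of capacity $M/2$;
- a *skeleton child* $D_s$ of capacity $5ML/k$.

The depth is at most $L$. Let $h(D)$ be the largest number of skeleton steps on a path down from $D$. At the root this is $H=O(\sqrt{L/\log L})$. So there are at most $(L+1)^{H+1}=O^*(1)$ nodes, and $\beta^H=O^*(1)$.

**Invariants.** Node $D$ stores a graph $E(D)$ on the points, with at most $M$ edges and maximum degree at most $2L$. The root stores the matching, inserted edge by edge. A leaf stores its edges explicitly. An inner node maintains the following.

1. It has at most $5M/k$ *blocks*. These are disjoint intervals of the list, kept in a balanced tree in list order. Each has a representative point and $k$ cells.
2. The blocks are partitioned into *groups*, each stored as an array.
3. Each edge of $E(D)$ is either *grouped* or stored in $D_o$, and $D_o$ stores nothing else. The two ends of a grouped edge lie in blocks of one group. Each end occupies a cell of its block.
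4. $E(D_s)$ is the skeleton. For each group $(B_1,\dots,B_s)$, it joins the representatives of $B_i$ and $B_{i+2^j}$ whenever $j\ge0$ and $i+2^j\le s$.

The skeleton has degree at most $2L$ and at most $5ML/k$ edges, as required. We add a block to a group by appending it. We remove a block by moving the last block into its position. Either change costs $O(L)$ skeleton updates, with deletions done first.

**Updates.** Each inner node has a counter, and starts with counter zero and no blocks.

- **Delete** clears the cells of a grouped edge, or deletes the edge from $D_o$.
- **Insert** inserts the edge into $D_o$ and adds 1 to the counter.
- **Break**, given up to four gaps, discards each block that straddles one of them and moves its grouped edges to $D_o$. It adds $k$ to the counter for each discarded block.

Every Insert or Break begins by **rebuilding** if the counter is at least $M/8$. A rebuild resets the counter and empties both subtrees. It scans the endpoints of $E(D)$ in list order, closing a block whenever it holds at least $k/2$ edge ends. There are then at most $4M/k+1\le5M/k$ blocks, each with at most $k/2+2L\le k$ ends. All edges become grouped, all blocks form one group, and its skeleton is inserted into $D_s$.

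To rearrange the list, call Break at every inner node, parents before children. Every surviving block lies within one piece and remains an interval. The balanced trees are then split and rejoined in $O^*(1)$ time.

**Splitting.** Suppose each block lies wholly inside or wholly outside an interval $I$. In each group, call the blocks on the less numerous side *minority blocks*, breaking ties arbitrarily. Let $\sigma$ be their total number, and let $x_g$ be the number of grouped edges crossing $I$.

The operation **Split** is allowed only if
$$x_g\le\alpha k\sigma.\tag{6}$$
It moves the crossing grouped edges to $D_o$. It also moves the minority blocks of each group into a new group. This preserves invariant 3.

**Lemma 10.** The capacities are never exceeded. Suppose each node receives at most one Break per operation. Then the total cost of updates, and the total of $\sigma$ over all Splits, are $O^*(N+T)$.

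*Proof.* A block moved by Split enters a group at most half as large as its old one. So it moves at most $L$ times between rebuilds. In that period the values of $\sigma$ sum to at most $5ML/k$. By (6), Splits send at most $5\alpha ML=M/(16L)$ edges to $D_o$.

The number of other insertions into $D_o$ is at most the counter, which never exceeds $M/8+4k\le M/4$. So $D_o$ stays within capacity.

Let $U(D)$ be the total number of Insert calls to $D$, plus $4kT$. Then $D$ rebuilds at most $8U(D)/M$ times. Hence $D_o$ receives at most $(1+\frac1{2L})U(D)$ insertions.

Each rebuild, together with the period after it, causes $O(ML^2/k)$ skeleton updates. So $D_s$ receives $O(U(D)L^2/k)\le U(D)$ insertions. For either child $D'$,
$$U(D')\le\Big(1+\frac1{2L}\Big)U(D)+4kT .$$
The depth is at most $L$, so $U(D)=O(N+kLT)$ for every node.

Deletions and emptying are charged to earlier insertions, and a rebuild costs $O^*(M)$. Summing over the $O^*(1)$ nodes gives both bounds. ∎

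### 5.3 Queries

Fix a query interval $I$, and let $x(D)$ be the number of edges of $E(D)$ that cross it. Say that $D$ is *prepared with value $Z(D)$* if $Z(D)\ge x(D)$ and two procedures are available.

- **Draw**, when $Z(D)>0$, returns each crossing edge with probability exactly $1/Z(D)$ and otherwise fails. It takes $O^*(1)$ time.
- **List** returns all crossing edges in $O^*(1+Z(D))$ time.

**Lemma 11.** Suppose no block of $D$ straddles an end of $I$, and $D_s$ is prepared. Then
$$\sigma/2\le x(D_s)\le2L\sigma .$$
The grouped edges of $D$ support Draw and List with value $Z_g=2kZ(D_s)$. List also finds the minority blocks.

*Proof.* Every crossing skeleton edge touches a minority block, which gives the upper bound.

Consider a group of size $s$. Call positions $a<b$ *separated* if their blocks lie on opposite sides of $I$. Route from $a$ to $b$ by adding the powers of two in the binary expansion of $b-a$, in increasing order. The *witness* of a separated pair is the first crossing edge on its route.

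If the route uses the edge $(i,i+2^j)$, then
$$a=i-\big((b-a)\bmod2^j\big).\tag{7}$$
So each edge witnesses at most $s$ pairs. A group with $\sigma'$ minority blocks has at least $\sigma's/2$ separated pairs. This gives the lower bound.

To draw a grouped edge, proceed as follows, failing if any step fails.

1. Draw an edge $(i,i+2^j)$ from $D_s$, and let $s$ be the size of its group.
2. Choose $b-a$ uniformly from $\{1,\dots,s\}$ and compute $a$ from (7). Require that $(a,b)$ is a separated pair whose witness is the drawn edge.
3. Choose one of $B_a,B_b$ uniformly, and one of its $k$ cells uniformly. Return the edge in that cell if it crosses $I$.

Each separated pair passes step 2 with probability $1/(sZ(D_s))$. So if a block has $s'$ blocks of its group on the opposite side, each of its cells is chosen with probability $s'/(2skZ(D_s))$.

A crossing edge occupies one cell on each side, and the two values of $s'$ sum to $s$. It is therefore returned with probability exactly $1/(2kZ(D_s))$.

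To list, first call List on $D_s$. In each group, the crossing edges of the form $(i,i+1)$ delimit the runs of blocks on the same side. Sorting them identifies the minority blocks. Scanning those blocks finds every crossing grouped edge, and reads $k\sigma\le Z_g$ cells. ∎

**Proof of Theorem 9.** Prepare a leaf by inspecting all its edges and setting $Z=x$. Prepare an inner node $D$, with $h=h(D)$, as follows.

1. Call Break at the two ends of $I$.
2. Prepare $D_s$ and set $Z_g=2kZ(D_s)$.
3. If $Z_g>0$, make $\Theta(\beta^h\log(NT/\delta))$ independent draws of a grouped edge. Call the test *low* if the fraction of successes is below $2\beta^{-h}$.
4. If the test is low, list the crossing grouped edges and the minority blocks. If (6) holds, Split and set $Z_g=0$. No grouped edge now crosses $I$.
5. Prepare $D_o$ and set $Z(D)=Z_g+Z(D_o)$.

Draw at $D$ draws a grouped edge with probability $Z_g/Z(D)$, and otherwise calls Draw at $D_o$. List combines the two lists. When $Z_g=0$, neither procedure uses $D_s$, so changes made to $D_s$ by Split do no harm.

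Draw follows one path down the tree. List visits each node at most once, and every node it visits has value at most $Z(D)$. Both therefore meet their time bounds. Their correctness does not depend on the outcomes of the tests.

Each test uses fresh randomness, and its draws succeed with probability $p=x_g/Z_g$. Apply Chernoff's bound conditionally on the past, and take a union bound over all tests. With probability at least $1-\delta/2$, every low test has $p<4\beta^{-h}$ and every other test has $p\ge\beta^{-h}$.

On this event we claim that preparation gives
$$Z(D)\le\beta^{h(D)}x(D).\tag{8}$$
This holds at leaves, so consider an inner node. If the test is not low, then $Z_g\le\beta^hx_g$. If it is low, then induction and Lemma 11 give
$$x_g<4\beta^{-h}\cdot2k\,\beta^{h-1}x(D_s)\le\frac{16kL\sigma}\beta=\alpha k\sigma .$$
So Split is performed and $Z_g$ becomes zero. In every case, adding the inductive bound for $D_o$ proves (8).

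The listing in step 4 costs $O^*(1+Z(D_s))=O^*(1+\sigma)$, by (8) and Lemma 11. It is always followed by a Split, so Lemma 10 bounds its total cost by $O^*(N+T)$. The tests cost $O^*(\log(2T/\delta))$ per query.

To answer a query, prepare the root. If its value is zero, there is no crossing edge. Otherwise call Draw up to $\lceil\beta^H\log(2T/\delta)\rceil$ times and return the first success. If all attempts fail, answer by scanning the whole matching. The answer is exactly uniform in either case. By (8), with probability at least $1-\delta/2$ no scan is ever needed. ∎

## 6. What remains open

Theorem 1 is sharp, and Theorem 3 is optimal up to a factor $m^{o(1)}$. I do not claim that Theorem 2 is optimal. I expect Kotzig's chain to mix in $m\operatorname{polylog}m$ steps, but have not proved it. Replacing $(1+y)^2$ by $1+y$ in Lemma 8 would suffice.

## References

1. B. Bals, S. P. Pissis, M. Tinca. Optimal enumeration of Eulerian trails in directed graphs. arXiv:2603.12894, 2026.
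2. K. Kurita, K. Wasa. Constant amortized time enumeration of Eulerian trails. *Theoret. Comput. Sci.*, 2022.
3. D. Kandel, Y. Matias, R. Unger, P. Winkler. Shuffling biological sequences. *Discrete Appl. Math.*, 1996.
4. C. Colbourn, W. Myrvold, E. Neufeld. Two algorithms for unranking arborescences. *J. Algorithms*, 1996.
5. N. Anari. Sampling directed Eulerian tours in $\tilde O(m^{3/2})$ time. arXiv:2605.29566, 2026.
6. G. Brightwell, P. Winkler. Counting Eulerian circuits is #P-complete. ALENEX/ANALCO, 2005.
7. P. Tetali, S. Vempala. Random sampling of Euler tours. *Algorithmica* 30, 376–385, 2001.
8. A. Kotzig. Eulerian lines in finite 4-valent graphs and their transformations. *Theory of Graphs* (Tihany, 1966), 219–230, 1968.
9. X. Chen, K. Liu. An FPRAS for counting common bases of two matroids. arXiv:2610.06724, 2026.
10. Q. Ge, D. Štefankovič. The complexity of counting Eulerian tours in 4-regular graphs. arXiv:1009.5019, 2010.
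11. OpenAI. Approximate counting of common bases of two matroids. Preprint, github.com/openai/math, 2026.
12. A.-S. Boudou, P. Caputo, P. Dai Pra, G. Posta. Spectral gap estimates for interacting particle systems via a Bochner-type identity. *J. Funct. Anal.*, 2006.
13. A. Göbel, M. Jenssen, M. Michelen, M. Pappik, W. Perkins, L. Schiller. A simple proof of rapid mixing on random regular graphs beyond uniqueness. arXiv:2606.27545, 2026.
14. T. Kaufman, I. Oppenheim. High order random walks: beyond spectral gap. *Combinatorica*, 2020.
15. V. L. Alev, L. C. Lau. Improved analysis of higher order random walks and applications. STOC, 2020.
16. T. Miao, Y. Yin. Sampling matchings in near-linear time. arXiv:2609.21936, 2026.
17. M. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. *J. ACM*, 1999.
18. G. Goranci, H. Räcke, T. Saranurak, Z. Tan. The expander hierarchy and its applications to dynamic graph algorithms. arXiv:2005.02369, 2020.
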